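\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremnn}{Theorem}
\newtheorem*{corollarynn}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\End}{\operatorname{End}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\ulim}{\operatorname{lim}_{\omega}}

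\begin{document}

\title{On quasiconformal maps and Whitney conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Whitney conditions along the smooth singular locus
of a complex hypersurface are invariant under quasiconformal
homeomorphisms of the ambient space, in every dimension. In
particular, Teissier's sequence $\mu^*$ is constant in a
quasiconformally trivial family of isolated hypersurface singularities.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_t:(\CC^n,0)\ra(\CC,0)$, $t\in(\CC^p,0)$, be a holomorphic
family of functions with isolated critical points. Let $X_t$ be the
zero set of $f_t$ and $X$ the union of the $X_t\times\{t\}$. The family
is Whitney equisingular if $X$ is smooth outside $Y=0\times\CC^p$ and
satisfies Whitney's conditions along $Y$. This happens exactly when the
sequence $\mu^*(f_t)$ of Milnor numbers of general linear sections is
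constant (see \cite{Te1}, \cite{BS2}).

Singularities can also be compared by homeomorphisms of the ambient
space. Diffeomorphisms preserve the Whitney conditions. Arbitrary
homeomorphisms do not: Brian\c{c}on and Speder \cite{BS1} found a
topologically trivial family which is not Whitney equisingular. In
between lie the bi-Lipschitz maps and the much larger class of
quasiconformal maps. The latter distort the shape of small balls by a
bounded amount, but need not preserve any rate of growth.

This raises the question: Do bi-Lipschitz maps, or even quasiconformal
maps, preserve the Whitney conditions?

Earlier work looks for bi-Lipschitz invariants of a single germ, see
\cite{RT} and \cite{BF}. Birbrair, Fernandes and Neumann \cite{BFN}
showed that the bi-Lipschitz type changes in the Brian\c{c}on--Speder
family. The closest result is due to Neumann and Pichon \cite{NP}: for
$n=3$ the outer Lipschitz geometry of $X_t$ determines $\mu^*(f_t)$. In
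higher dimension this approach meets the metric form of Zariski's
multiplicity problem, only recently solved in $\CC^4$ \cite{Sa2}. The
multiplicity is constant when the Milnor number is \cite{FP}, but it is
not a topological invariant \cite{OA}, and in higher codimension it is
not a bi-Lipschitz invariant \cite{BFSV}. We know of no earlier answer
to the question for $n\ge4$ or, in the quasiconformal case, for $n=3$.

We will compare families without comparing the numbers $\mu^*$ of their
members. Say that two families $f'$ and $f$ are \emph{quasiconformally
equivalent} if for all small $t$ there are $K$-quasiconformal
homeomorphisms
$$h_t:(U'_t,\,X'_t\cap U'_t,\,0)\longrightarrow(U_t,\,X_t\cap U_t,\,0),$$
where $K$ is independent of $t$, and the open sets $U_t,U_t'\subset\CC^n$
contain a fixed ball about $0$ and lie in a fixed bounded set. We assume
no continuity in $t$ and no subanalyticity. A family is
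\emph{quasiconformally trivial} if it is equivalent to a constant one.

Our main result answers the question for ambient maps, in all
dimensions.

\begin{theoremnn}\
\begin{enumerate}
\item[(A)] Let $X'$ and $X$ be germs of reduced hypersurfaces in
$(\CC^N,0)$ with smooth singular loci $Y'$ and $Y$. Suppose that a germ
of quasiconformal homeomorphism of $(\CC^N,0)$ maps $X'$ onto $X$. If
$(X'\setminus Y',Y')$ satisfies Whitney's conditions, then so does
$(X\setminus Y,Y)$.
\item[(B)] Let $f'$ and $f$ be quasiconformally equivalent families of
isolated hypersurface singularities. If $f'$ is Whitney equisingular,
then so is $f$.
\end{enumerate}
\end{theoremnn}

\begin{corollarynn} For all $n$ and $p$,
\begin{enumerate}
\item the constancy of $\mu^*$ is a quasiconformal, and in particular an
ambient bi-Lipschitz, invariant of families;
\item $\mu^*$ is constant in every quasiconformally trivial family;
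\item if $\mu^*$ is not constant, as in the Brian\c{c}on--Speder family,
then no germ of quasiconformal homeomorphism of $(\CC^{n+p},0)$ maps
$X_0\times\CC^p$ onto $X$.
\end{enumerate}
\end{corollarynn}

The proof uses nearby cycles of a local system of infinite order on the
complement of $X$. Magnifying the family at the scale $|x|=|t|^a$ gives a
perverse sheaf $\GG_a$ on $\CC^n$. The Whitney conditions hold if all
the $\GG_a$ are conical. A quasiconformal equivalence makes $\GG_a$
homeomorphic to its cone at infinity, so the monodromy at infinity
extends to an automorphism of $\GG_a$. This automorphism computes the
local monodromy at any point where $\GG_a$ is not conical. Its eigenvalues
are too large to be compatible with the smoothness of $X_t\setminus0$.

Passing to limits of rescaled homeomorphisms is an idea used by Sampaio
\cite{Sa1} for tangent cones. Our computation on a resolution follows
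A'Campo \cite{AC2} and Sabbah \cite{Sab}. Lemma \ref{stokes} is a form
of the description of the monodromy at infinity by Stokes matrices
(see \cite{Mal}).

Section 2 reviews the Whitney conditions, and Section 3 introduces the
sheaves $\GG_a$. Section 4 contains the only use of quasiconformality.
In Section 5 we prove the Theorem, assuming some lemmas on monodromy
which are proved in Section 6.

Sheaves have complex coefficients unless another field is indicated.
``Perverse'' means perverse up to a shift. Monodromy means
counterclockwise parallel transport.

\section{The Whitney Conditions}

We collect the classical criteria for equisingularity and draw two
consequences. Write $f(x,t)=f_t(x)$.

\begin{theorem}\label{classical}\
\begin{enumerate}
\item (\cite{Te1}, \cite{BS2}, \cite{Te2}) A family is Whitney
equisingular if and only if $\mu^*$ is constant. In that case, on
$X\setminus Y$ and as $(x,t)\ra0$,
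$$|\partial_tf|=O(|x|\,|\partial_xf|),\qquad
|\langle\partial_xf,x\rangle|=o(|x|\,|\partial_xf|).$$
\item (\cite{LS}, \cite{Te1}) If $\mu(f_t)$ is constant, then near the
origin $\partial_xf$ vanishes only on $Y$, and Thom's condition
$|\partial_tf|=o(|\partial_xf|)$ holds as $(x,t)\ra0$.
\item (\cite{AC1}, \cite{Le1}, \cite{Ma0}) The homotopy type of the
Milnor fiber of a reduced hypersurface germ depends only on its
embedded topological type. The Milnor fiber is acyclic only for a
smooth germ.
\item (\cite{Ma1}) If the critical locus of a function $f$ is
$0\times\CC^p$, and the vanishing cycles $\phi_f\CC$ are locally constant
on it, then Thom's condition holds.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{muconst}
In both parts of the Theorem, $X$ is the total space of a family $f$
with constant Milnor number. After a change of coordinates we may assume
that $f$ is a polynomial in $x$.
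\end{lemma}

\begin{proof}
In (B) the first claim follows from Theorem \ref{classical}-(3). In (A),
the same result shows that the homeomorphism maps $Y'$ onto $Y$. Choose
coordinates with $Y=0\times\CC^p$, and let $f$ be a reduced equation of
$X$. The Milnor fibers along $Y'$, hence those along $Y$, are bouquets
of a fixed number of $(n-1)$-spheres, where $n=N-p$. So the perverse
sheaf $\phi_f\CC$ has a single cohomology sheaf, of constant rank on
$Y$. By perversity this sheaf has no sections supported on a proper
analytic subset of $Y$, so it is locally constant. By Theorem
\ref{classical}-(4), $\partial_xf$ vanishes only on $Y$. Hence the $f_t$
have isolated critical points with constant Milnor number $\mu$.

Let $J\subset\CC\{x,t\}$ be the ideal generated by $\partial_xf$. The
quotient by $J$ is free of rank $\mu$ over $\CC\{t\}$, and the $x_i$ act
nilpotently on it. Thus $(x)^{2\mu+1}\subset(x)J^2$. By Tougeron's
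implicit function theorem \cite{To}, a change of coordinates fixing $t$
and $Y$ takes $f$ to its Taylor polynomial of degree $2\mu$ in $x$.
\end{proof}

Next we show that a Whitney equisingular family is approximately
invariant under dilations.

\begin{lemma}\label{dilation}
Let $f'$ be Whitney equisingular. Let $y_j=(0,t_j)\ra0$, let
$0<r_j\ra0$, and put $X'_{(j)}=(X'-y_j)/r_j$. There are continuous local
flows, defined on balls of radii tending to $\infty$, which preserve
$X'_{(j)}$ and $\CC^n\times0$. Their time $\log r$ maps converge locally
uniformly to the multiplication by $r$, for every $r>0$.
\end{lemma}

\begin{proof}
Consider $e=x\partial_x+(t-t_j)\partial_t$ on the ball of radius
$\sqrt{r_j}$ about $y_j$. By Theorem \ref{classical}-(1),
$|e(f')|\le\eps_j|x||\partial_xf'|$ on $X'\setminus Y'$, with
$0<\eps_j\ra0$. So at each point of $X'\setminus Y'$ we can make $e$
tangent to $X'$ by adding a vector in the $x$-directions of length at
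most $\eps_j|x|$. A partition of unity gives a smooth vector field $e'$
outside $Y'$, tangent to $X'$, with the same $t$-components as $e$ and
with $|e'-e|\le2\eps_j|x|$.

Along its trajectories $\log|x|$ has bounded derivative. Hence the flow
of $e'$ never reaches $Y'$, and it extends continuously to $Y'$ by the
flow of $e$. After rescaling by $r_j$, the convergence follows from
Gronwall's inequality.
\end{proof}

\section{The Rescaled Sheaves}

We recall the specialization of sheaves, and attach to a family one
perverse sheaf for each scale. General references are \cite{KS} and
\cite{Sc}.

Let $\cH$ be a constructible complex on $M\times\CC$, with $M$ a complex
manifold. Let $s$ be the last coordinate and $\cH_s$ the restriction to
$M\times\{s\}$. The functors $\psi_s$ and $\phi_s$ of nearby and
vanishing cycles are exact on perverse sheaves, and we denote their
monodromy by $T$. They commute with proper direct images. They also
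commute with restriction to $L\times\CC$, if $L\subset M$ is transversal
to the strata in $M\times0$ of an adapted Whitney stratification. We
write $\MS$ for the microsupport.

\begin{theorem}\label{limit}(\cite{Gi}, \cite{Ma1}-\S3)
The set $\MS(\psi_s\cH)$ consists of the limits of sequences of points of
$\MS(\cH_{s})$ as $s\ra0$, $s\neq0$.
\end{theorem}

Let $\GG$ be an algebraically constructible complex on a vector space
$V$. It is \emph{monodromic} if its cohomology sheaves are locally
constant along the $\CC^*$-orbits. Equivalently,
$\langle\xi,v\rangle=0$ for all $(v,\xi)\in\MS(\GG)$. Transport around
the orbits then defines an automorphism $\tau$ of $\GG$, which is the
identity on the stalk at $0$. For general $\GG$, denote by $\GG(wv)$ the
pull-back under $(v,w)\mapsto wv$, $w\in\CC^*$, and put
$$\nu_0\GG=\psi_w\,\GG(wv),\qquad \nu_\infty\GG=\psi_{1/w}\,\GG(wv).$$
These complexes are monodromic, and on both $\tau$ is the monodromy as
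$w$ goes around a circle \cite{Ve}. If $\GG$ is monodromic, both are
isomorphic to $\GG$, with the same $\tau$.

The functor $\nu_\infty$ is exact on perverse sheaves. By Theorem
\ref{limit} it kills no nonzero object. Applying this to the image of an
endomorphism, we see that for perverse $\GG$ the map
\begin{equation}\label{inj}
\End(\GG)\longrightarrow\End(\nu_\infty\GG)\quad\text{is injective.}
\end{equation}

Let $\LL$ be the rank one local system on $\CC^*$ with monodromy $2$,
extended by zero to $\CC$. For a nonzero holomorphic function $g$ on a
manifold put $\FF_g=g^*\LL$. This is a perverse sheaf. Its microsupport
is that of the extension by zero of the constant sheaf on $\{g\ne0\}$.
It consists of limits of multiples of $dg$, and contains the conormal
space of $\{g=0\}$ (see \cite{Ma1}-\S3).

For the rest of the section, $f$ is a one-parameter family with constant
Milnor number, polynomial in $x$.

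\begin{definition}
For a rational number $a=k/m\ge0$ let
$$\GG_a=\psi_s\,\FF_{f(s^kv,\,s^m)}.$$
\end{definition}

This perverse sheaf does not depend on the choice of $k$ and $m$, up to
isomorphism. For $a>0$ it is defined on $V=\CC^n$. It is algebraically
constructible, since $f(s^kv,s^m)$ extends meromorphically to $\PP^n$
times a disc. We regard $\GG_0$ as a germ at the origin, which is enough
to define $\nu_0\GG_0$.

\begin{lemma}\label{zero}
$\GG_0\cong\FF_{f_0}$.
\end{lemma}

\begin{proof}
The cone of $\FF_{f_0}\ra\GG_0$ is $\phi_t\FF_f$. It is perverse and
supported at the origin, so it lives in one degree. Its Euler
characteristic is $1-\chi(X_t\cap B)$, where $B$ is a Milnor ball of
$f_0$ and $t\neq0$ is small. This is zero because $\mu(f_t)=\mu(f_0)$.
\end{proof}

\begin{proposition}\label{criterion}
If $\GG_a$ is monodromic for all $a>0$, then $f$ is Whitney
equisingular.
\end{proposition}

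\begin{proof}
Condition (a) holds by Theorem \ref{classical}-(2). Condition (b) will
follow if $\langle\partial_xf,x\rangle=o(|x||\partial_xf|)$ on
$X\setminus Y$. It suffices to check this along holomorphic arcs
$(x(s),t(s))$ through the origin. If $t(s)\equiv0$, it follows from
$\langle\partial_xf,dx/ds\rangle=0$.

Otherwise we may assume $t=s^m$ and $x=s^kv(s)$, with $k\geq1$ and
$v(0)\ne0$. Let $\xi$ be a limit of $\partial_xf/|\partial_xf|$ along the
arc. By Theorem \ref{limit}, $(v(0),\xi)\in\MS(\GG_{k/m})$. Hence
$\langle\xi,v(0)\rangle=0$.
\end{proof}

\section{Quasiconformal Limits}

Here we show that, under the hypotheses of the Theorem, the map
(\ref{inj}) is bijective for the sheaves $\GG_a$. Since our
homeomorphisms are not subanalytic, we take limits along a non-principal
ultrafilter $\omega$ on $\NN$. We use the following standard compactness
property.

\begin{theorem}\label{compact}(\cite{Va}, \cite{He})
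Let $g_j$ be $K$-quasiconformal embeddings into $\RR^d$, $d\geq 2$, of
balls about $0$ whose radii tend to $\infty$. Assume $g_j(0)=0$ and
$\max_{|x|=1}|g_j(x)|=1$. Then along $\omega$ the maps $g_j^{\pm1}$
converge locally uniformly to $g^{\pm1}$, for a $K$-quasiconformal
homeomorphism $g$ of $\RR^d$.
\end{theorem}

Let $\mathbf{k}$ be a field and $\mathbf{k}^\omega$ its ultrapower. Give
$\NN\cup\{\omega\}$ the topology in which the points of $\NN$ are isolated
and the neighborhoods of $\omega$ are the sets $J\cup\{\omega\}$,
$J\in\omega$. Let $\cH_j$ be uniformly bounded complexes of
$\mathbf{k}$-sheaves, defined on open sets which exhaust a vector space
$V$. Together they form a complex on an open subset of $V\times\NN$.
Take its derived direct image to $V\times(\NN\cup\{\omega\})$ and restrict
to $V\times\{\omega\}$. The result is a complex $\ulim\cH_j$ of
$\mathbf{k}^\omega$-sheaves on $V$, with
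\begin{equation}\label{stalk}
H^i(\ulim\cH_j)_v=\varinjlim_{\delta\ra0}\ \prod_\omega
H^i(B_\delta(v),\cH_j),
\end{equation}
where $\prod_\omega$ denotes the ultraproduct. We indicate extension of
scalars by a subscript.

\begin{lemma}\label{ultra}\
\begin{enumerate}
\item If the $g_j$ are open embeddings and $g_j^{\pm1}\ra g^{\pm1}$ locally
uniformly along $\omega$, then
$\ulim g_j^*\cH_j\cong g^*\ulim\cH_j$.
\item If $\cH$ is constructible near $V\times0$ in $V\times\CC$ and
$0\ne s_j\ra0$, then
$\ulim\cH_{s_j}\cong(\psi_s\cH)_{\mathbf{k}^\omega}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $g_j$ and $g$ together form a homeomorphism between
neighborhoods of $V\times\{\omega\}$. This gives (1). For (2), lift the
$s_j$ to the universal cover of the punctured disc. Restriction gives a
morphism $\psi_s\cH\ra\ulim\cH_{s_j}$. For small $\delta$ and then large
$j$, the map $H^i(\psi_s\cH)_v\ra H^i(B_\delta(v),\cH_{s_j})$ is an
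isomorphism of finite dimensional spaces. By (\ref{stalk}), the morphism
becomes an isomorphism after extension of scalars.
\end{proof}

Now let $f$ be as in Lemma \ref{muconst}. Fix a holomorphic arc
$\gamma:(\CC,0)\ra(\CC^p,0)$ and a rational number $a=k/m>0$. Let $\GG$ be
the sheaf $\GG_a$ of the one-parameter family $f(x,\gamma(t))$. For part
(A) we need to magnify the whole of $\CC^n\times\CC^p$.

\begin{lemma}\label{total}
Let $\cH=\FF_{f(s^kv,\,\gamma(s^m)+s^ku)}$. Then $\psi_s\cH$ is the
pull-back of $\GG$ under the projection $(v,u)\mapsto v$.
\end{lemma}

\begin{proof}
By Thom's condition, the covectors $\xi\,dv+\zeta\,du$ in $\MS(\cH_s)$
satisfy $|\zeta|=o(|\xi|)$ as $s\ra0$, uniformly over compact sets. By
Theorem \ref{limit}, $\zeta=0$ on $\MS(\psi_s\cH)$. So $\psi_s\cH$ is
the pull-back of its restriction $\GG'$ to $u=0$ (\cite{KS}-5.4.5).

It remains to see that the natural map $\GG'\ra\GG$ is an isomorphism.
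Let $B$ be a small closed ball about a point $v$, so that $\partial B$ is
non-characteristic for $\GG'$. For small $s\ne0$, Theorem \ref{limit}
shows that $\partial B\times\{u\}$ is non-characteristic for $\cH_s$ when
$|u|\le1$. Hence the direct image of $\cH_s|_{B\times\{|u|<1\}}$ on the
ball $\{|u|<1\}$ is constant (\cite{KS}-5.4.17). Its cohomology over a
small closed ball about $u=0$ computes $\GG'_v$, and its stalk at $u=0$
computes $\GG_v$.
\end{proof}

\begin{proposition}\label{end}
Under the hypothesis of (A) or of (B),
$$\dim\End(\GG)=\dim\End(\nu_\infty\GG).$$
\end{proposition}

\begin{proof}
We treat (B) first. Choose $0\ne s_j\ra0$, and put $t_j=\gamma(s_j^m)$ and
$\rho_j=s_j^k$. Let $r_j$ be the largest radius such that $h_{t_j}$ maps
the ball $B_{r_j}(0)$ into $B_{|\rho_j|}(0)$. The maps $h_t^{-1}$ are
equicontinuous at $0$, being $K$-quasiconformal and uniformly bounded on
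a fixed ball. So $r_j\ra0$. By Theorem \ref{compact}, the maps
$$g_j(x)=h_{t_j}(r_jx)/\rho_j$$
converge along $\omega$ to a $K$-quasiconformal homeomorphism $g$ of
$\CC^n$. Put $\KK=\CC^\omega$ and $\EE_j=g_j^*\FF_{f(\rho_jv,t_j)}$. By
Lemma \ref{ultra},
$$\ulim\EE_j\cong g^*\GG_\KK .$$
The sheaf $\EE_j$ is the extension by zero of a local system on the
complement of $X'_{t_j}/r_j$. So it is isomorphic to its pull-back under
the flow of Lemma \ref{dilation}. By Lemma \ref{ultra}-(1), $g^*\GG_\KK$
is isomorphic to its pull-back under every positive dilation.

Hence the homeomorphisms $d_j(v)=g(j\,g^{-1}(v))$ satisfy
$d_j^*\GG_\KK\cong\GG_\KK$. They are $K^2$-quasiconformal and fix $0$, and
$R_j=\max_{|v|=1}|d_j(v)|$ tends to $\infty$. The maps $e_j=d_j/R_j$
converge along $\omega$ to a homeomorphism $e$, and
$$e_j^*\big(\GG_\KK(R_jv)\big)\cong\GG_\KK .$$
Apply Lemma \ref{ultra} once more, now over $\KK$. With
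$\KK'=\KK^\omega$ we get
$$e^*(\nu_\infty\GG)_{\KK'}\cong\GG_{\KK'}.$$
The dimension of the space of endomorphisms in the derived category is
invariant under homeomorphisms. For algebraically constructible
complexes it is finite and invariant under extension of scalars. This
proves the claim for (B).

For (A), let $h$ be the given homeomorphism and $y_j=h^{-1}(0,t_j)\in Y'$.
Repeat the argument on $\CC^{n+p}$ with
$$g_j(y)=\big(h(y_j+r_jy)-(0,t_j)\big)/\rho_j,$$
where $r_j\ra0$ is chosen so that $\max_{|y|=1}|g_j(y)|=1$. By Lemma
\ref{total} we obtain the equality for the pull-back of $\GG$ to
$\CC^{n+p}$. This pull-back commutes with $\nu_\infty$ and does not
change $\End$.
\end{proof}

\section{From Endomorphisms to Whitney Conditions}

We now prove the Theorem, using the lemmas of the next section. The
Corollary follows from the Theorem and Theorem \ref{classical}-(1). For
its part (3), note that such a homeomorphism would force the singular
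locus of $X$ to be $Y$, by Theorem \ref{classical}-(3).

We need the conservation of vanishing cycles under deformation. Let
$\cH$ be constructible near $(v,0)\in L\times\CC$, where $L$ is a vector
space. Fix an adapted Whitney stratification in which $L\times0$ is a
union of strata. It satisfies Thom's condition for $s$ \cite{BMM}. Let
$z$ be a linear form on $L$ with at most an isolated stratified critical
point at $v$. Take a small closed ball $B$ about $v$, then a much smaller
closed disc $\Delta$ about $z(v)$, and then $0<|s|\ll1$. Put
$$Q=Rz_*\big(\cH_s|_{B\cap z^{-1}(\Delta)}\big).$$
We write $(\phi_z\,\cdot\,)_q$ for the stalk at $q$ of $\phi_{z-z(q)}$, and
similarly for $\psi_z$.

\begin{theorem}\label{conserve}(\cite{Le2}, \cite{Sc})
The complex $Q$ is constructible, with finitely many singular points, all
in the interior of $\Delta$. Compatibly with endomorphisms of $\cH$,
\begin{enumerate}
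\item $H^*(\Delta,Q)=H^*(\psi_s\cH)_v$;
\item on $\partial\Delta$, the cohomology of $Q$ is the local system with
fiber $H^*(\psi_z\psi_s\cH)_v$ and monodromy $T$;
\item the vanishing cycles of $Q$ at $c$, with their monodromy, are the
direct sum of the $(\phi_z\cH_s)_q$ over the finitely many stratified
critical points $q\in B$ with $z(q)=c$.
\end{enumerate}
\end{theorem}

This is an application of Thom's isotopy lemma: by Thom's condition, $z$
is a stratified submersion on $\partial B\cap z^{-1}(\Delta)$ for all
small $s$.

\begin{proposition}\label{conical}
Let $f$ be a one-parameter family with constant Milnor number,
polynomial in $x$, and let $\GG=\GG_a$ with $a=k/m>0$. Assume that
$\dim\End(\GG)=\dim\End(\nu_\infty\GG)$, and that all eigenvalues of
$\tau$ on $\nu_\infty\GG$ have absolute value at least $4$. Then $\GG$ is
monodromic.
\end{proposition}

\begin{proof}
By (\ref{inj}) there is an automorphism $\theta$ of $\GG$ with
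$\nu_\infty\theta=\tau$, and it has the same minimal polynomial as $\tau$.

Fix Whitney stratifications adapted to $\GG$, to $\GG(v/\eps)$ near
$\eps=0$, and to $\FF_{f(s^kv,s^m)}$ near $s=0$. Choose a very general flag
$$V=L_n\supset L_{n-1}\supset\ldots\supset L_0=0$$
and linear forms $z_i$ on $L_i$ with kernel $L_{i-1}$. Outside the
origin, $L_i$ is transversal to all strata in $V$, in $\{\eps=0\}$ and in
$\{s=0\}$. The stratified critical points of $z_i$ on $L_i$ are isolated.
We prove by descending induction on $i\geq 1$ that
\begin{enumerate}
\item[(a$_i$)] the stalk of $\nu_\infty(\GG|_{L_i})$ at the origin is zero;
\item[(b$_i$)] $(\phi_{z_i}(\GG|_{L_i}))_v=0$ for all $v\in L_i\setminus0$.
\end{enumerate}
Statement (a$_n$) holds because $\tau$ is the identity on this stalk and
$1$ is not an eigenvalue of $\tau$.

Assume (a$_i$), and write $L=L_i$, $z=z_i$. Apply Theorem \ref{conserve}
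at the origin to $\GG|_L(v/\eps)$, whose nearby cycles are
$\nu_\infty(\GG|_L)$. By (a$_i$) the resulting complex $Q$ has
$H^*(\Delta,Q)=0$.

Outside the origin $\nu_\infty(\GG|_L)=(\nu_\infty\GG)|_L$, by
transversality. The rotations of $L$ realize the monodromy of $z$ on $B$.
So the monodromy of $Q$ around $\partial\Delta$ is induced by $\tau$, that
is, by $\theta$. By Lemma \ref{stokes}, $\theta$ induces the local
monodromy on all vanishing cycles of $Q$.

The form $z$ has finitely many critical points for $\GG|_L$, and for small
$\eps$ their multiples by $\eps$ all lie in $B\cap z^{-1}(\Delta)$. We
conclude that $T=\theta$ on
$$\Phi_v=H^*(\phi_z(\GG|_L))_v$$
for every $v\in L$. In particular, all eigenvalues of $T$ on $\Phi_v$ have
absolute value at least $4$.

Let $v\ne0$. Near $v$, the sheaf $\GG|_L$ is perverse and equals
$\psi_s(\FF_{f(s^kv,s^m)}|_{L\times\CC})$. For small $s\ne0$, the equation
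$f(s^kv,s^m)=0$ defines a smooth reduced hypersurface in $L$ near $v$.
This follows from Theorem \ref{classical}-(2), the transversality of $L$,
and Thom's condition for $s$. Lemma \ref{det} gives
$$|\det(T\,|\,\Phi_v)|=2^{\dim\Phi_v}.$$
Therefore $\Phi_v=0$, which is (b$_i$).

It follows that $0$ is the only possible singular point of $Q$, so
$H^*(Q)_0=H^*(\Delta,Q)=0$. For small $B$ and $\eps$, the stalk $Q_0$
computes the stalk of $\nu_\infty(\GG|_{L_{i-1}})$ at the origin. This is
(a$_{i-1}$), and the induction is complete.

The microsupport of $\GG$ is the union of the closed conormal spaces of
the strata $S$ with nonzero normal Morse data. Suppose that the closure
of one of these, of dimension $d$, is not a cone. Then $d<n$, and the
image of $S\setminus 0$ in $\PP(V)$ has dimension $d$. So $L_{n-d}$ meets
$S$ transversally at a point $v\ne0$. There $L_{n-d}$ is a normal slice
and $z_{n-d}$ is a nondegenerate covector. Hence
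$(\phi_{z_{n-d}}(\GG|_{L_{n-d}}))_v$ is the normal Morse data of $S$,
contradicting (b$_{n-d}$). So all these closures are cones, and
$\langle\xi,v\rangle=0$ on $\MS(\GG)$.
\end{proof}

\begin{proof}[Proof of Theorem]
Let $f$ be as in Lemma \ref{muconst}. By Theorem \ref{classical}-(1) we
must show that $\mu^*(f_t)$ is constant. The locus where $\mu^*$ is larger
than its general value is analytic. So it suffices to prove constancy
along every holomorphic arc $\gamma$ through $0$. Let $\GG_a$ be the
sheaves of the family $f(x,\gamma(t))$. By Proposition \ref{criterion} it
is enough to show that each $\GG_a$, $a>0$, is monodromic.

Let $\Sigma_0(a)$ and $\Sigma_\infty(a)$ be the sets of eigenvalues of
$\tau$ on $\nu_0\GG_a$ and on $\nu_\infty\GG_a$. Let $a_1<\ldots<a_r$ be
positive rational numbers which include the given $a$ and the finite set
$A$ of Lemma \ref{chain}. Put $a_0=0$. By Lemmas \ref{zero} and
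\ref{large}, the elements of $\Sigma_0(a_0)$ have absolute value at least
$4$.

Suppose that this holds for $\Sigma_0(a_{i-1})$. By Lemma \ref{chain} it
holds for $\Sigma_\infty(a_i)$. By Propositions \ref{end} and
\ref{conical}, $\GG_{a_i}$ is monodromic. Then
$\Sigma_0(a_i)=\Sigma_\infty(a_i)$, and we can go on to $a_{i+1}$. Thus
all the $\GG_{a_i}$ are monodromic.
\end{proof}

\section{Monodromy}

This section supplies the four lemmas used above. The first two concern
the monodromy of a linear form, and the last two the monodromy $\tau$.

\begin{lemma}\label{stokes}
Let $Q$ be a constructible complex on a closed disc $\Delta$, with
singular points $c_1,\ldots,c_r$ in the interior and with
$H^*(\Delta,Q)=0$. Let $\theta$ be an automorphism of $Q$ which acts on
$E=H^*(Q)_\eta$, $\eta\in\partial\Delta$, as the monodromy around
$\partial\Delta$. Then $\theta$ acts on the vanishing cohomology $\Phi_i$
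at each $c_i$ as the local monodromy $T$.
\end{lemma}

\begin{proof}
Join $\eta$ to the $c_i$ by disjoint paths. They give maps
$\can_i:E\ra\Phi_i$ and $\var_i:\Phi_i\ra E$, commuting with $\theta$.
The monodromy $T_i$ of $E$ around $c_i$ satisfies
$$T_i=1+\var_i\can_i,\qquad \can_iT_i=T\can_i.$$
For a suitable numbering, $\theta=T_1\cdots T_r$ on $E$. The exact
sequence of the pair $(\Delta,\eta)$ shows that
$\bigoplus\can_i:E\ra\bigoplus\Phi_i$ is an isomorphism.

Let $E_i=\bigcap_{j\ne i}\ker\can_j$. This subspace is stable under
$\theta$, it is fixed pointwise by $T_j$ for $j\ne i$, and $\can_i$ maps it
isomorphically onto $\Phi_i$. For $e\in E_i$ we have
$\theta e=T_1\cdots T_ie$. Since $T_1,\ldots,T_{i-1}$ fix $\theta e$, we
get $T_ie=\theta e$. Now apply $\can_i$.
\end{proof}

\begin{lemma}\label{det}
Let $F$ be holomorphic near $(v,0)\in L\times\CC$. Assume that
$F(\cdot,s)=0$ defines a smooth reduced hypersurface, possibly empty, in
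a fixed neighborhood of $v$ for all small $s\ne0$. Let $z$ be a nonzero
linear form as in Theorem \ref{conserve} for $\cH=\FF_F$, and let
$\Phi=H^*(\phi_z\psi_s\FF_F)_v$. Then $|\det(T\,|\,\Phi)|=2^{\dim\Phi}$.
\end{lemma}

\begin{proof}
For a graded vector space $H$ with an automorphism $T$ put
$$\ell(H)=\sum_i(-1)^i\log_2|\det(T\,|\,H^i)|.$$
The sheaf $\phi_z\psi_s\FF_F$ is perverse and has isolated support at $v$,
so $\Phi$ lives in one degree. We must therefore show
$\ell(\Phi)=\chi(\Phi)$.

Let $Q$ be as in Theorem \ref{conserve}. The monodromy of $Q$ around
$\partial\Delta$ is the product of the local monodromies. Also $\ell$
takes the same value on nearby and on vanishing cycles, because $T$ acts
trivially on the stalk. Hence
$$\ell(\Phi)=\sum_q\ell(\Phi_q),\qquad\chi(\Phi)=\sum_q\chi(\Phi_q),$$
where $\Phi_q=H^*(\phi_z\FF_{F(\cdot,s)})_q$ and $q$ runs over the critical
points in $B\cap z^{-1}(\Delta)$.

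If $\Phi_q\ne0$, then $q$ lies on the smooth hypersurface $F(\cdot,s)=0$
and is a critical point of the restriction of $z$ to it. Since
$dz\ne0$, there are local coordinates $(y,u)$ at $q$ in which the
hypersurface is $u=0$ and $z-z(q)=g(y)+u$. In these coordinates the sheaf
is $\CC\boxtimes\LL$.

By the Thom--Sebastiani theorem for constructible complexes \cite{Ma2},
$T$ on $\Phi_q$ is the tensor product of the monodromies of $\phi_g\CC$
and of $\phi_u\LL$. The first has roots of unity as eigenvalues, and the
second is multiplication by $2$. (If $\dim L=1$, only the second factor
is present.) So all eigenvalues have absolute value $2$, and
$\ell(\Phi_q)=\chi(\Phi_q)$.
\end{proof}

\begin{lemma}\label{large}
If $f_0$ has multiplicity at least $2$, then all eigenvalues of $\tau$
on $\nu_0\FF_{f_0}$ have absolute value at least $4$.
\end{lemma}

\begin{proof}
Put $G(v,w)=f_0(wv)$, so that $\nu_0\FF_{f_0}=\psi_w\FF_G$. Take a log
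resolution $\pi$ of $G$ which is an isomorphism outside its zero set. By
proper base change it suffices to consider the stalks of
$\psi_{w\circ\pi}\FF_{G\circ\pi}$.

In suitable local coordinates $w=\prod y_i^{k_i}$, and $G$ is a unit
times $\prod y_i^{N_i}$. Since $w^2$ divides $G$, we have $N_i\ge2k_i$.
Choose $i$ with $k_i>0$. Rotating $y_i$ once realizes $\tau^{k_i}$. It
returns every point to itself, and it multiplies the coefficients by
$2^{N_i}$. Hence $\tau^{k_i}=2^{N_i}$ on the stalk.
\end{proof}

\begin{lemma}\label{chain}
For a one-parameter family $f$ as in Section 3, there is a finite set
$A\subset\QQ_{>0}$ with the following property. If $0\le a<b$ are rational
and no element of $A$ lies strictly between them, then $\tau$ has the same
eigenvalues on $\nu_0\GG_a$ and on $\nu_\infty\GG_b$.
\end{lemma}

\begin{proof}
Put $G(v,\eps,t)=f(\eps v,t)$. Let $\pi$ be a log resolution of
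$\eps\,t\,G$ over a neighborhood of the origin, which is an isomorphism
outside the zero set of this function. Let $k_i$ and $m_i$ be the orders
of $\eps$ and $t$ along the components $E_i$ of the total transform. If
$(k_i,m_i)\ne(0,0)$, call $k_i/m_i\in[0,\infty]$ the slope of $E_i$. Let $A$
be the set of finite positive slopes.

Both sheaves in the statement are iterated nearby cycles of $\FF_G$.
For the exponent $k/m$, equal to $a$ or to $b$, substitute
\begin{equation}\label{subst}
(\eps,t)=(s^kw,\,s^m).
\end{equation}
Take $\psi_s$, and then $\psi_w$ for $a$, respectively $\psi_{1/w}$ for
$b$. In both cases $\tau$ is the monodromy obtained by turning $\eps$ with
$t$ fixed. By proper base change, the two sheaves are the direct images
of the analogous complexes $\mathcal{N}_a$ and $\mathcal{N}_b$ on
$Z=\pi^{-1}(\eps=t=0)$.

The stalk of these complexes at $y\in Z$ is the cohomology of
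$\FF_{G\circ\pi}$ on the fiber over the point (\ref{subst}) in a small
polydisc about $y$. Here $|w|$ is small for $a$ and large for $b$, and then
$|s|$ is sufficiently small. Let $\alpha\le\beta$ be the smallest and the
largest slope of the components through $y$.

If $\alpha=\beta$, then $|\eps|$ is comparable to $|t|^\alpha$ on the
polydisc. Both fibers are empty, and both stalks are zero.

If $\alpha<\beta$, we can choose the local coordinates so that $\eps$ and
$t$ are monomials. Then $G$ is a unit times a monomial. Let
$C\subset\RR^2$ be the open cone spanned by the $(k_i,m_i)$ for the
components through $y$. The fiber over $(\eps,t)\in(\CC^*)^2$ is nonempty
exactly when $(-\log|\eps|,-\log|t|)$ lies in a fixed translate of $C$.

In logarithmic polar coordinates, such a fiber is the product of a convex
set, a fiber of a fixed homomorphism of compact tori, and a fixed
polydisc. So the cohomology groups of the nonempty fibers form a local
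system over a connected base, on which the loop defining $\tau$ is
central.

The fiber is nonempty for $\mathcal{N}_a$ if and only if
$\alpha\le a<\beta$. It is nonempty for $\mathcal{N}_b$ if and only if
$\alpha<b\le\beta$. These conditions are equivalent, as no slope lies
strictly between $a$ and $b$. Therefore $\mathcal{N}_a$ and $\mathcal{N}_b$
have isomorphic stalks, compatibly with $\tau$. The same description shows
that both are constructible with respect to the strata defined by the
$E_i$.

Fix $\zeta\in\CC^*$. The generalized $\zeta$-eigenspaces of $\tau$ on
$\mathcal{N}_a$ and $\mathcal{N}_b$ have the same local Euler
characteristics. Integrating over the fibers of $\pi$, the same holds for
the generalized eigenspaces on $\nu_0\GG_a$ and $\nu_\infty\GG_b$ near the
origin. These are monodromic perverse sheaves. Such a sheaf is zero if and
only if its local Euler characteristics vanish near the origin. So $\zeta$
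is an eigenvalue on one if and only if it is an eigenvalue on the other.
\end{proof}

\end{document}
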